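\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\MM}{\mathcal M}
\newcommand{\fm}{\mathfrak M}
\newcommand{\ch}{\mathcal H}
\newcommand{\co}{\mathcal O}
\newcommand{\nc}{\mathbb C}
\newcommand{\nz}{\mathbb Z}
\newcommand{\chat}{\hat c}
\newcommand{\vac}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\KdV}{\mathrm{KdV}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{ex}[thm]{Example}

\begin{document}
\addtocounter{section}{-1}
\title[Field theories from $N=2$ vertex superalgebras]{Cohomological Field Theories from\\ $N=2$ Vertex Superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a cohomological field theory, defined in all genera, to every unitary, strongly rational $N=2$ vertex operator superalgebra whose parity is given by its charge. This couples the corresponding diagonal superconformal theory to topological gravity, with no target space, superpotential or semisimplicity assumption. We show that the twisted conformal blocks are unitary local systems, and that they map to holomorphic forms on an orbifold compactification of $\MM_{g,n}$. The classes of the theory are Hermitian products of these forms. In particular, they have a pure Hodge type, and the diagonal ones are nef up to a constant. The minimal models give the $r$-spin theories and hence the $\KdV_r$ hierarchies.
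\end{abstract}
\maketitle

\section{Introduction}

The moduli spaces $\M_{g,n}$ of stable curves are tied together by their gluing maps. A cohomological field theory (CohFT), in the sense of Kontsevich and Manin \cite{KM}, is a system of cohomology classes compatible with these maps. Jarvis, Kimura and Vaintrob \cite{JKV} showed that a suitable virtual class on the moduli space of $r$-spin curves yields such a system, and they proved in genus zero Witten's conjecture \cite{W} that its potential solves the $\KdV_r$ hierarchy. The virtual class was then constructed by Polishchuk and Vaintrob \cite{PV}. The conjecture was proved by Faber, Shadrin and Zvonkine \cite{FSZ}, and the theory was extended to quasi-homogeneous singularities by Fan, Jarvis and Ruan \cite{FJR}.

In physics, the $r$-spin theory is the first case of a much more general construction. A unitary $N=2$ superconformal field theory can be twisted \cite{EY} and then coupled to topological gravity \cite{KLi,DVV,BCOV}. The $r$-spin theory is the outcome for the minimal model of level $r-2$. The algebro-geometric constructions replace the superconformal theory by a geometric model of it, such as a variety or a singularity. A general superconformal theory does not come with such a model.

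In this paper we carry out the construction for the superconformal theories themselves, in the rational case. The input is a chiral algebra $V$ of central charge $3\chat$, subject to the conditions of Definition~\ref{df:adm}. The output is a CohFT in all genera on the space
\[
\ch=\bigoplus_M P_M\otimes\overline{P_M},
\]
where $M$ runs over the simple $V$-modules and $P_M\subset M$ is the space of chiral primaries \cite{LVW}. The class attached to states of charges $(q_i,q_i')$ has Hodge type
\[
\Bigl(\chat(g-1)+\sum q_i,\ \ \chat(g-1)+\sum q_i'\Bigr),
\]
which extends the formula for the degree of the $r$-spin class. It is represented by a sum of forms $f\wedge\overline{f'}$ with $f,f'$ holomorphic. This gives a positivity property which is not a consequence of the CohFT axioms.

The formula for $f$, as a correlation function of supercurrents, is due to the physicists quoted above. Forms of this kind on uncompactified moduli spaces appear in the work of Segal, of Getzler \cite{Ge}, of Kimura, Stasheff and Voronov \cite{KSV}, and of Huang and Zhao \cite{HZ}. The principle that a trivialization of the circle action should extend them over the boundary is due to Kontsevich; see Costello \cite{Co}. Moriwaki \cite{Mo} recently constructed the topological field theory, that is, the degree-zero part, from a unitary full $N=(2,2)$ vertex algebra. Characteristic classes of conformal blocks also give CohFTs \cite{DGT2}. Those are always semisimple, and they are different from ours.

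To reach all genera we need a positive Hermitian form on the twisted conformal blocks which is flat and compatible with sewing. The known unitarity theorems do not apply directly, because the twisted algebra has odd fields of integral weight and is not self-dual. We deduce the form from the untwisted theory by descent along the Abel-Jacobi map. It is then used twice: to pair $f$ with $\overline{f'}$, and to prove that $f$ is closed.

Two limitations should be stated at the outset. We treat the diagonal theory of $V$, and not other modular invariants. Also, we do not prove Virasoro constraints for those of our theories which are not generically semisimple.

In the first section we review $N=2$ vertex superalgebras and state the results on conformal blocks which we use. In the second section we prove that the twisted blocks are unitary and satisfy a sewing theorem. In the third section we recall the axioms of a CohFT and state the main result, Theorem~\ref{th:main}. In the fourth section we construct the classes and verify the axioms. Finally, in the fifth section, we identify the theories of the minimal models with the $r$-spin theories, and we conclude with a conjecture.

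\section{$N=2$ vertex superalgebras and conformal blocks}

All tensor products of super vector spaces follow the Koszul sign rule.

\subsection{Admissible algebras}

The $N=2$ algebra is generated by a Virasoro field $L$ of central charge $3\chat$, a primary field $J$ of weight $1$, and odd primary fields $G^\pm$ of weight $3/2$, with
\begin{gather*}
[J_m,J_n]=\chat\, m\,\delta_{m+n,0},\qquad [J_m,G^\pm_s]=\pm G^\pm_{m+s},\qquad \{G^\pm_s,G^\pm_t\}=0,\\
\{G^+_s,G^-_t\}=2L_{s+t}+(s-t)J_{s+t}+\chat\,(s^2-\tfrac14)\delta_{s+t,0}.
\end{gather*}
Eigenvalues of $J_0$ are called \emph{charges}. In a unitary module $J_n^\dagger=J_{-n}$ and $(G^+_s)^\dagger=G^-_{-s}$.

\begin{df}\label{df:adm}
Let $V$ be a simple unitary vertex operator superalgebra, with even part $U$ and odd part $F$, whose conformal structure extends to a unitary $N=2$ structure with $\chat>0$. We call $V$ \emph{admissible} if the following hold.
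\begin{enumerate}
\item The charges of $U$ are even integers, and those of $F$ are odd integers.
\item $U$ is strongly rational, that is, simple, self-dual, of CFT type, rational and $C_2$-cofinite.
\item $U$ is completely unitary, that is, its simple modules are unitary and its category of modules is a unitary modular category under the natural forms \cite{G2}.
\end{enumerate}
\end{df}

\begin{rems}
\

\begin{enumerate}
\item According to the recent preprint \cite{OA}, condition (3) follows from unitarity and (2).
\item Condition (1) is mild. If the charges of $V$ are rational, it holds for the fixed subalgebra of the product of $e^{\pi iJ_0}$ with the parity operator. This subalgebra contains the $N=2$ fields, and it inherits (2) by \cite{CM}.
\end{enumerate}
\end{rems}

\begin{ex}\label{ex:list}
The minimal models, with $\chat=(r-2)/r$, are admissible. So are their tensor products, and the extensions of these by spectral flow which are the chiral algebras of the Gepner models. So is the tensor product of $2d$ free fermions with the vertex algebra of an even positive definite lattice of rank $2d$. The Kazama-Suzuki cosets \cite{KS} of a compact simple group by its maximal torus are Heisenberg cosets. They satisfy (2) by \cite{CKLR}, and so give admissible algebras for every group and level.
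\end{ex}

From now on $V$ is admissible. Modules are untwisted and $\nz/2$-graded, and we allow odd isomorphisms between them. Every weak $U$-module is a direct sum of simple ordinary modules \cite{ABD}. There are finitely many simple $U$-modules, and their weights are rational \cite{DLM}.

\begin{lm}\label{lm:mod}
Let $M$ be a weak $V$-module generated by a simple $U$-submodule $N$ of pure parity. Then $M$ is simple and unitary, and it is determined by $N$. Moreover $M=N\oplus N^\flat$, where $N^\flat=F\cdot N$ is a simple $U$-module not isomorphic to $N$.
\end{lm}

\begin{proof}
The submodule generated by $N$ is spanned by the vectors $v_kn$ with $v\in V$ and $n\in N$. Thus $M=N\oplus F\cdot N$. Since $V$ is simple, $F\cdot F=U$, so no nonzero vector is killed by all modes of $F$. Hence every nonzero submodule meets $N$, and $M$ is simple. A simple $U$-submodule of $F\cdot N$ also generates $M$, so it is all of $F\cdot N$. The charges of $N$ and $N^\flat$ are different modulo $2$. If $N$ generates two modules $M_1$ and $M_2$, the diagonal copy of $N$ generates a simple submodule of $M_1\oplus M_2$, which is the graph of an isomorphism.

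Apply the last statement to $M$ and the complex conjugate of its contragredient. It shows that the unitary form on $N$ extends to a nondegenerate invariant Hermitian form on $M$, which is definite on $N^\flat$. For $0\ne n\in N$ of weight $h$ and charge $q$ we have
\begin{equation}\label{eq:pos}
(G^-_sn,G^-_sn)+(G^+_{-s}n,G^+_{-s}n)=\bigl(2h-2sq+\chat(s^2-\tfrac14)\bigr)(n,n).
\end{equation}
The right side is positive for large $s$. So the form is positive on $N^\flat$.
\end{proof}

\subsection{The topological twist}

The field $T=L+\frac12\partial J$ is a second conformal structure on $V$, of central charge zero, with $T_0=L_0-\frac12J_0$. We refer to the eigenvalues of $T_0$ as \emph{twisted weights}. By condition (1), they are integers on $V$. The fields
\[
Q(z)=G^+(z)=\sum Q_nz^{-n-1},\qquad b(z)=G^-(z)=\sum b_nz^{-n-2}
\]
are primary for $T$, of weights $1$ and $2$.

Let $M$ be a simple $V$-module. Equation~(\ref{eq:pos}) with $s=\frac12$ shows that $T_0\ge0$ on $M$, and that $Q_0$ and $b_0$ vanish on
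\[
P_M:=\ker T_0 .
\]
Positive modes lower the twisted weight. Therefore
\begin{equation}\label{eq:kill}
T_na=b_na=Q_na=0\qquad\text{for } a\in P_M,\ n\ge0 .
\end{equation}

Put $H=J/2$, so that $H_0$ has integer eigenvalues on $U$. For a $U$-module $N$ and $k\in\nz$, the \emph{spectral flow} $N^{(k)}$ is the space $N$ with vertex operators
\[
Y\Bigl(z^{kH_0}\exp\Bigl(-k\sum_{n>0}\frac{H_n}{n}(-z)^{-n}\Bigr)v,\ z\Bigr).
\]
It is simple if $N$ is, and $U^{(k)}\boxtimes N\cong N^{(k)}$ \cite{HLi}. The operators $J_0$ and $L_0$ act on $N^{(k)}$ by $J_0+k\chat/2$ and $L_0+kH_0+k^2\chat/8$. In particular, $L_0$ acts on $N^{(-1)}$ by $T_0+\chat/8$. So the twisted weights of a simple module are rational and have finite multiplicities.

We write $N^\vee$ or $M^\vee$ for the contragredient with respect to $T$. Note that $P_{M^\vee}=P_M^*$, and that $J_0$ acts on $M^\vee$ as the transpose of $\chat-J_0$.

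\subsection{Conformal blocks}

Let $W$ be a conformal vertex superalgebra with integer weights. Let $C$ be a smooth compact curve with points $x_1,\dots,x_n$, at least one on each component, and local coordinates $z_i$. A \emph{conformal block} for modules $N_1,\dots,N_n$ is a linear form $\varphi$ on $\bigotimes N_i$ with the following property. For each $m\in\bigotimes N_i$, the $n$ series obtained by letting $Y(\cdot,z_i)$ act on the $i$-th factor are the expansions of a single meromorphic section of the dual vertex algebra bundle, with poles only at the $x_i$.

We use the following formal properties, for which see \cite{FBZ}. Adding a point carrying the module $W$ does not change the space of blocks. This is called \emph{propagation}. It defines correlation functions $\varphi(m;v_1(y_1),\dots,v_k(y_k))$, whose expansions at the $x_i$ and along the diagonals are given by vertex operators. The blocks have a projectively flat connection over the moduli space of pointed curves with coordinates, and propagation is parallel. The ambiguity in the connection is a scalar independent of the modules, and it is absent when the central charge is zero.

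Let $\widetilde C$ be a curve with two additional points $x',x''$, and let $C_u$ be obtained from it by the identification $z'z''=u$. The \emph{sewing} of a block $\psi$ on $\widetilde C$, with a module $N$ at $x'$ and its contragredient at $x''$, is the series
\[
S\psi(m)=\sum_h u^h\,\psi(m\otimes\id_{N(h)}),
\]
where $N(h)$ is the weight space of weight $h$.

\begin{thm}[\cite{DGT,G1,GZ}]\label{th:sew}
Let $W$ be a purely even, $C_2$-cofinite vertex operator algebra with weights in $\nz_{\ge0}$, all of whose modules are semisimple. Then its blocks form vector bundles of finite rank. The sewing series converges absolutely and locally uniformly in families. The map $S$, summed over all simple $N$, is an isomorphism onto the blocks of $C_u$. It is parallel up to a scalar independent of the modules, and it is parallel if the central charge is zero.
\end{thm}

The version in \cite{GZ} does not require $W$ to be self-dual or of CFT type. It therefore applies to both $(U,L)$ and $(U,T)$. We denote the blocks of $(U,L)$, $(U,T)$ and $(V,T)$ by
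\[
B_L(C;N_\bullet),\qquad B_T(C;N_\bullet),\qquad E(C;M_\bullet),
\]
respectively.

Fix a representative of each isomorphism class of simple $U$-modules. A \emph{norm} on a simple module is an isomorphism with its representative, given up to a number of absolute value one.

\begin{df}
A \emph{projective unitary structure} on a system of blocks consists of positive definite Hermitian forms on the blocks of normed simple modules, together with a rule assigning a dual norm to the contragredient of a normed module. We require that parallel transport, permutation of the points, propagation and sewing be isometries up to positive factors \emph{which do not depend on the modules}. Here disconnected curves carry the product form, and the sum over $N$ in the source of $S$ is orthogonal. If all the factors are $1$, we speak of a \emph{unitary structure}.
\end{df}

Sewing is symmetric in $x'$ and $x''$, so passing to the dual norm is an involution.

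\begin{thm}[\cite{DW,Tu}]\label{th:unit}
If $U$ is strongly rational and completely unitary, then $B_L$ has a projective unitary structure.
\end{thm}

This combines two results. The blocks of a strongly rational vertex operator algebra form the modular functor of its modular category of modules \cite{DW} (see also \cite{BK}). The modular functor of a unitary modular category is unitary \cite[Chapter IV]{Tu}. The quantum dimensions which occur in the gluing formula are absorbed in the dual norms.

\section{Unitarity of the twisted blocks}

\subsection{The even part}

We compare $B_T$ with $B_L$ by allowing an arbitrary line bundle. The modes $H_n$, $n\ge0$, integrate to an action of $\nc[[z]]^\times$ on $U$. The vertex algebra bundle of $(U,L)$ can therefore be twisted by a line bundle $A$ on $C$. We normalize this so that correlation functions of a field of charge $q$ acquire a factor $A^{-q/2}$. Given trivializations of $A$ near the $x_i$, we obtain spaces of blocks $B(C,A;N_\bullet)$. The modes of $L$ and $H$ define a projectively flat connection on them over the moduli space of all these data \cite[Chapters 7, 17, 18]{FBZ}. Its scalar ambiguity depends only on the central terms of the algebra, and not on the modules.

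The following identifications are immediate from the definitions.
\begin{enumerate}
\item[(a)] For $A=\co$ we obtain $B_L$.
\item[(b)] For $A=\omega_C$, trivialized by the $dz_i$, we obtain $B_T$.
\item[(c)] The blocks do not change if we replace $A$ by $A(kx_i)$, multiply its trivialization by $z_i^{-k}$, and replace $N_i$ by $N_i^{(-k)}$.
\end{enumerate}
They respect the projective connections. Indeed, $T=L+\partial H$ is the action of vector fields lifted to $\omega_C$, and spectral flow is conjugation by $z_i^k$.

Let $D=\sum k_jp_j$ be a divisor disjoint from the $x_i$, with all $k_j=\pm1$. Propagation and (c) give
\begin{equation}\label{eq:div}
B(C,\co(D);N_\bullet)=B_L(C;N_\bullet,U^{(k_1)},U^{(k_2)},\dots),
\end{equation}
where $U^{(k_j)}$ is placed at $p_j$. By (b) and (c) we also have
\begin{equation}\label{eq:log}
B_T(C;N_\bullet)=B\bigl(C,\ \omega_C(\textstyle\sum x_i);\ N_\bullet^{(-1)}\bigr).
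\end{equation}

\begin{lm}\label{lm:charge}
On a connected curve of genus $g$, a block in $B_T$ vanishes on vectors whose total charge is different from $\chat(1-g)$.
\end{lm}

\begin{proof}
Write $\omega_C(\sum x_i)=\co(D)$ and apply (\ref{eq:log}) and (\ref{eq:div}). The flows add $-n\chat/2+(2g-2+n)\chat/2$ to the total charge. By the residue theorem for $J$, a block in $B_L$ is supported in total charge zero.
\end{proof}

\begin{prop}\label{pr:proj}
The blocks $B_T$ have a projective unitary structure.
\end{prop}

\begin{proof}
We first construct forms on $B(C,A;N_\bullet)$ for all $A$. Fix $g$, $n\ge1$ and $d$. Let $\mathcal P$ be the moduli space of pointed curves with coordinates and a line bundle of degree $d$, trivialized near the points. Let $\mathcal D_e$ be the moduli space of pointed curves with coordinates and a divisor $D$ as above, of degree $d$, with $e$ poles and with coordinates at the $p_j$. We assume that $D$ has at least one zero. The space $\mathcal D_e$ is connected, and $D\mapsto\co(D)$ maps it to $\mathcal P$.

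The fiber of $\mathcal P$ over a pointed curve is homotopy equivalent to the generalized Jacobian of $(C,\sum x_i)$. Its fundamental group $H_1(C\setminus\{x_i\},\nz)$ is generated by moving one zero of $D$ along loops. Hence $\pi_1(\mathcal D_e)\to\pi_1(\mathcal P)$ is onto. By (\ref{eq:div}) and Theorem~\ref{th:unit}, the pullback of $\bigoplus_{N_\bullet}B(C,A;N_\bullet)$ to $\mathcal D_e$ has a Hermitian form which is parallel up to one overall factor. This form therefore descends to $\mathcal P$.

The result does not depend on $e$. To see this, add a zero $p$ and a pole $p'$ to $D$, and let $p$ tend to $p'$. The corresponding map to $\mathcal P$ is holomorphic at $p=p'$. Let $\varphi$ be a projectively parallel section of $B$ near this point. The right side of (\ref{eq:div}) is identified with the left side by evaluation on the flowed vacuum vectors. Since $U^{(1)}\boxtimes U^{(-1)}=U$, the section $\varphi$ is, up to a scalar function independent of $N_\bullet$, the sewing of a block $\psi$ with a fixed three-point block of type $(U^{(1)},U^{(-1)},U)$. Comparing leading terms at $p=p'$ shows that $\psi$ is the propagation of $\varphi|_{p=p'}$, times a constant independent of $N_\bullet$. Sewing and propagation are projective isometries for $B_L$, so the forms for $e$ and $e+1$ agree.

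Now define the forms on $B_T$ by (\ref{eq:log}), identifying norms on $N$ with norms on $N^{(-1)}$. They are projectively parallel and symmetric. Propagation at a point $x$ is a projective isometry. Indeed, if $\omega_C(\sum x_i+x)=\co(D)$, then $\omega_C(\sum x_i)=\co(D-x)$, and both spaces are identified with the same space $B_L$, with $U^{(-1)}$ at $x$.

It remains to consider sewing. Sewing is parallel, so it is enough to treat one curve $\widetilde C$ of each topological type. Choose a meromorphic differential $\alpha$ on $\widetilde C$ with simple zeros and poles. We require that it have poles at all the $x_i$, and residues $1$ and $-1$ at $x'$ and $x''$. Choose coordinates in which $\alpha=dz'/z'$ and $\alpha=-dz''/z''$. Then $\alpha$ descends to $C_u$. Use $\alpha$ on both curves to pass from (\ref{eq:log}) to (\ref{eq:div}). The modules $N$ and $N^\vee$ become $N^{(-1)}$ and its ordinary contragredient. The sewing map of $B_T$ becomes $u^{-\chat/8}$ times that of $B_L$, which is a projective isometry.
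\end{proof}

\begin{lm}\label{lm:norm}
The forms of Proposition~\ref{pr:proj} can be rescaled to a unitary structure on $B_T$.
\end{lm}

\begin{proof}
For all $g$ and $n\ge1$ there are nonzero blocks, for instance for the modules $U^{(2-2g)},U,\dots,U$. So the factors which we are about to remove are well defined.

The connection on $B_T$ is flat, and its monodromy multiplies the forms by a positive character of the mapping class group. By Theorem~\ref{th:sew}, a Dehn twist acts on the summand $N$ by the root of unity $e^{2\pi iT_0}$. Dehn twists generate the pure mapping class group, which has finite index in the full one. Hence the character is trivial. We can thus choose parallel symmetric forms, unique up to one constant for each $(g,n)$. Requiring propagation to be isometric leaves one constant for each $g$.

Sewing commutes with propagation, so its factor depends only on the genera involved. Fix the constant in genus zero so that the sewing of two spheres is isometric. Then fix the constant in genus $g$, inductively, so that non-separating sewing is isometric. To treat a separating sewing, write the blocks on both sides as iterated non-separating sewings of blocks on spheres, and perform the separating sewing first. This shows that it is isometric too.
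\end{proof}

Sewing with the canonical pairing of $N$ and $N^\vee$, regarded as a block on the sphere, is parallel transport. Consequently this block has length one.

\subsection{The superalgebra}

Every $V$-block is a $U$-block, and the connections are compatible. Thus $E$ is a flat subbundle of a finite sum of bundles $B_T$. It is $\nz/2$-graded by the parity of a linear form.

\begin{prop}\label{pr:sew}
Sewing is a parallel isomorphism
\[
S:\bigoplus_M E(\widetilde C;M_\bullet,M,M^\vee)\longrightarrow E(C_u;M_\bullet),
\]
where $M$ runs over the simple $V$-modules.
\end{prop}

\begin{proof}
By propagation we may assume that every component of $\widetilde C$ contains one of the $x_i$. Correlation functions on $\widetilde C$ are then determined by their expansions at the $x_i$. In particular, a block vanishes if it vanishes on $\bigotimes M_i\otimes X$, for a subspace $X$ which generates $M\otimes M^\vee$.

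If $M=N\oplus N^\flat$, then $S\Psi$ is the sum of two $U$-sewings. It therefore converges, and the same holds when a field of $V$ is inserted at a point $y$. The resulting functions of $y$ on the two sides of the neck agree on the neck, by the definition of $M^\vee$. So $S\Psi$ is a $V$-block. The map $S$ is parallel and injective, by Theorem~\ref{th:sew}, Lemma~\ref{lm:mod} and the previous paragraph.

To prove surjectivity, let $\varphi\in E(C_u;M_\bullet)$. Propagate it to points $y=(y_1,\dots,y_k)$ outside the neck, each carrying $V$. As a $U$-block, the result is uniquely a sum $\sum_NS\psi^y_N$ over the simple $U$-modules. Each $\psi^y_N$ is single-valued and parallel in $y$. It therefore extends to all configurations of points in the punctured curve $\widetilde C$. Sewings along disjoint circles commute. Hence the expansions of $\psi^y_N$ for $y_j\to x_i$ and for $y_j\to y_l$ are given by vertex operators, as they are for $\varphi$. Its expansions for $y_j\to x'$ and $y_j\to x''$ are given by finitely many intertwining operators of $U$, by Theorem~\ref{th:sew}. Being single-valued, they are Laurent series with finitely many polar terms.

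For $n\in N$ and $n'\in N^\vee$, take iterated Laurent coefficients of $\psi^y_N(\,\cdot\otimes n\otimes n')$ at $x'$ and $x''$. Let $\mathcal W$ be the span of the resulting linear forms on $\bigotimes M_i$. Inserting one more field and taking a Laurent coefficient at $x'$ or $x''$ defines an operator on $\mathcal W$. It is well defined, because the correlation function is determined by its expansions at the $x_i$. The expansions along the diagonals and the residue theorem give the Jacobi identity at each of $x'$, $x''$. They also show that the operators at the two points supercommute. So $\mathcal W$ is a weak $V\otimes V$-module, generated by a quotient of the $U\otimes U$-module $N\otimes N^\vee$. (This is the construction of dual fusion products, cf.~\cite{GZ}.)

By Lemma~\ref{lm:mod}, applied to each factor, either $\mathcal W=0$, or $N$ lies in a simple $V$-module $M$ and $\mathcal W\cong M\otimes M^\vee$. Evaluation gives a block $\Psi_N\in E(\widetilde C;M_\bullet,M,M^\vee)$, whose propagations restrict to the $\psi^y_N$. We put $\Psi_N=0$ if $\mathcal W=0$.

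We claim that $\Psi_N=\Psi_{N^\flat}$. Insert a field of $F$ at a point in the neck, and cut along two circles, one on each side of this point. Consider the component of $\varphi$ with labels $N^\flat$ and $N$ on the two circles. Cutting first along the circle labeled $N$ shows that it is the product of $\Psi_N|_{N^\flat\otimes N^\vee}$ with the three-point block given by the action of $F$ on $N$. Cutting first along the other circle gives the same expression with $\Psi_{N^\flat}$ in place of $\Psi_N$. So the two blocks agree on $N^\flat\otimes N^\vee$, which generates $M\otimes M^\vee$. This proves the claim. Calling the common value $\Psi_M$, we obtain $\varphi=\sum_MS\Psi_M$.
\end{proof}

\begin{prop}\label{pr:unit}
For simple modules $M_i$, the bundles $E(C;M_\bullet)$ have parallel, positive definite Hermitian forms for which the two parities are orthogonal, and for which permutations, propagation and sewing are isometries.
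\end{prop}

\begin{proof}
Let $M=N\oplus N^\flat$ be a simple $V$-module, and choose norms on $F$, $N$ and $N^\flat$. Let $\kappa(N)$ be the squared length of the three-point block of type $(F,N,(N^\flat)^\vee)$ given by the action of $F$ on $N$. For $M=V$ we have $\kappa(U)=1$, and we scale the norm on $F$ so that $\kappa(F)=1$.

Consider the four-point block $\langle n',Y(v,y)Y(v',y')n\rangle$, with $v,v'\in F$, $n\in N$ and $n'\in N^\vee$. It can be sewn through $N^\flat$ or through $U$. Computing its length in both ways gives
\[
\kappa(N)\kappa(N^\flat)=\kappa(F)=1 .
\]
We can therefore choose the ratio of the norms on $N$ and $N^\flat$ so that $\kappa(N)=\kappa(N^\flat)=1$. The dual norms on $M^\vee$ have the same property, since they involve the same three-point blocks.

Let $C$ be connected of genus $g$, and let $\varphi\in E(C;M_\bullet)$ have pure parity. A \emph{component} of $\varphi$ is its restriction to $\bigotimes N_i$, where each $N_i$ is one of the two summands of $M_i$, and the total parity is that of $\varphi$. We claim that all components have the same length.

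Take summands $N_i$ of the opposite total parity. Propagate $\varphi$ to a point $y$, and restrict it to $\bigotimes N_i\otimes F$. The length of this block does not depend on $y$. For $y$ near $x_i$, the block is the sewing of a three-point block of length one with the component of $\varphi$ in which $N_i$ is replaced by $N_i^\flat$. So two components which differ in exactly two places have the same length, and the claim follows.

Define $\|\varphi\|^2$ to be $2^{-g}$ times the squared length of a component, and declare the two parities orthogonal. This form is positive definite, parallel and symmetric, and it is preserved by propagation.

For sewing, we may again assume that each component of $\widetilde C$ contains some $x_i$. Different modules $M$ give orthogonal subspaces. In the non-separating case, a component of $S\Psi$ is the sum of two orthogonal $U$-sewings of components of $\Psi$. This is compensated by the factor $2^{-g}$. In the separating case, for $\Psi_1$ and $\Psi_2$ of pure parity, exactly one of $N$ and $N^\flat$ contributes to a given component of $S(\Psi_1\otimes\Psi_2)$. Reversing both parities selects the other one. So $S$ is an isometry in both cases.
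\end{proof}

\section{Cohomological field theory}

\subsection{Axioms}

Let $\ch$ be a finite-dimensional super vector space. Let $\eta$ be an even, nondegenerate, supersymmetric form on $\ch$, with inverse $\Delta\in\ch\otimes\ch$.

\begin{df}
A \emph{CohFT with flat identity} $e_0\in\ch$ is a collection of even maps $\Lambda_{g,n}:\ch^{\otimes n}\to H^\bullet(\M_{g,n},\nc)$, for $2g-2+n>0$, with the following properties.
\begin{enumerate}
\item[\bf C1.] $\Lambda_{g,n}$ is $S_n$-equivariant.
\item[\bf C2.] The pullback of $\Lambda_{g,n}$ under a separating gluing map is $\Lambda_{g_1,n_1+1}\otimes\Lambda_{g_2,n_2+1}$, with $\Delta$ inserted at the two new points.
\item[\bf C3.] The pullback of $\Lambda_{g,n}$ under the non-separating gluing map is $\Lambda_{g-1,n+2}(\,\cdot\otimes\Delta)$.
\item[\bf C4.] $\Lambda_{g,n+1}(\,\cdot\otimes e_0)=\pi^*\Lambda_{g,n}$, where $\pi$ forgets the last point, and $\Lambda_{0,3}(\gamma\otimes\gamma'\otimes e_0)=\eta(\gamma,\gamma')$.
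\end{enumerate}
\end{df}

\subsection{The theory of an admissible algebra}

\begin{thm}\label{th:main}
Let $V$ be admissible. There is a CohFT $\Lambda$ on $\ch=\bigoplus_MP_M\otimes\overline{P_M}$, with flat identity $e_0=\vac\otimes\overline\vac$, given by formula~(\ref{eq:Lambda}) below. It has the following properties, for $a_i,a_i'\in P_{M_i}$ of charges $q_i,q_i'$.
\begin{enumerate}
\item The class $\Lambda_{g,n}(\bigotimes_i a_i\otimes\overline{a_i'})$ lies in $H^{p,p'}(\M_{g,n})$, where
\[
p=\chat(g-1)+\sum q_i,\qquad p'=\chat(g-1)+\sum q_i' .
\]
It is zero unless $p$ and $p'$ are integers.
\item The class $\Lambda_{g,n}(\bigotimes_i a_i\otimes\overline{a_i})$ is a fourth root of unity times a class which has nonnegative degree on every $p$-dimensional subvariety of $\M_{g,n}$. It is zero only if $\varphi(\bigotimes a_i;b(y_1),\dots,b(y_p))$ vanishes for all curves and all blocks $\varphi$.
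\end{enumerate}
\end{thm}

This theorem is proved in Section~\ref{sec:verify}.

If $V$ itself contains an odd chiral primary, then $\ch$ has a nonzero odd part, and the theory is not semisimple at any point. This happens for the lattice examples in Example~\ref{ex:list} and for the Gepner models with $\chat=3$. These theories are therefore not produced by the Givental-Teleman reconstruction \cite{Te}.

\section{Virtual classes}

\subsection{Holomorphic forms}

Let $M_1,\dots,M_n$ be simple modules with $P_{M_i}\ne0$. Their twisted weights are integers, so changes of coordinates act on them. Hence $E(C;M_\bullet)$ descends to a unitary local system $E=E_{g,n}(M_\bullet)$ on $\MM_{g,n}$. For $n=0$ it is defined by propagation.

Let $a=\bigotimes a_i$ with $a_i\in P_{M_i}$, and let $\varphi\in E$. The correlation function
\[
\varphi\bigl(a;b(y_1),\dots,b(y_p)\bigr)
\]
is a quadratic differential in each $y_j$. It is antisymmetric and regular on the diagonals, because the modes of $b$ anticommute. By (\ref{eq:kill}), it is independent of the coordinates $z_i$ and has at most simple poles at the $x_i$. So it is an element of $\bigwedge^pH^0(C,\omega_C^2(\sum x_i))$, which is the fiber of $\Omega^p_{\MM_{g,n}}$.

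To fix signs, let $\tau_j$ be local coordinates on $\MM_{g,n}$. Write $b(\partial_j)$ for an insertion of $b$ paired with the Kodaira-Spencer class of $\partial/\partial\tau_j$. Treating the $d\tau_j$ as odd, put
\begin{equation}\label{eq:f}
f(\varphi\otimes a)=\varphi\Bigl(a;\ \exp\sum_jd\tau_j\,b(\partial_j)\Bigr).
\end{equation}
This is an even holomorphic map $f:E\otimes\bigotimes P_{M_i}\to\Omega^\bullet$. It is multiplicative under disjoint union of curves. If the $a_i$ have charges $q_i$, then Lemma~\ref{lm:charge} shows that only the term of degree $p=\chat(g-1)+\sum q_i$ can be nonzero.

\subsection{Boundary behavior}

Let $\ell$ be a common denominator for the twisted weights of all simple $V$-modules. Let $\fm_{g,n}$ be the stack obtained from $\M_{g,n}$ by taking an $\ell$-th root of the smoothing parameter of each node. It is smooth and proper, and its coarse space is that of $\M_{g,n}$. So it is a compact K\"ahler orbifold with the same complex cohomology as $\M_{g,n}$. By Proposition~\ref{pr:sew}, the $\ell$-th power of every Dehn twist acts trivially on $E$. Hence $E$ extends to a unitary local system on $\fm_{g,n}$.

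\begin{prop}\label{pr:ext}
For every local parallel section $\varphi$ of $E$, the form $f(\varphi\otimes a)$ is holomorphic and closed on $\fm_{g,n}$. Near a general point of a boundary divisor, the pullback of $f(S\Psi\otimes a)$ to the divisor is
\[
f(\Psi\otimes a\otimes\id_{P_M})\qquad\text{for }\Psi\in E(\widetilde C;M_\bullet,M,M^\vee).
\]
In particular, this pullback is zero if $P_M=0$.
\end{prop}

\begin{proof}
Consider a curve with one node. Choose a versal family $\widetilde C_\tau$ of its pointed normalization, obtained by varying the complex structure outside fixed discs around $x'$ and $x''$. Then $(\tau,t)$, with $t^\ell=u$, are coordinates on a chart of $\fm_{g,n}$. By Proposition~\ref{pr:sew}, the parallel sections of $E$ on this chart are spanned by the $S\Psi$, with $\Psi$ parallel in $\tau$.

The Kodaira-Spencer classes of the $\partial/\partial\tau_j$ are supported outside the neck. That of $u\,\partial/\partial u$ is represented by the vector field $z'\partial/\partial z'$ on the neck. Pairing $b$ with it inserts the operator $b_0$ at $x'$. The sewing series converges locally uniformly in the positions of the inserted fields, so we may integrate it term by term. We obtain
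\[
f(S\Psi\otimes a)=\sum_ht^{\ell h}\Bigl(\alpha_h+\beta_h\wedge\frac{dt}{t}\Bigr).
\]
Here $\alpha_h$ and $\beta_h$ are holomorphic forms in $\tau$. The form $\alpha_h$ is given by (\ref{eq:f}) on $\widetilde C_\tau$, with $\id_{M(h)}$ inserted at $x',x''$. Up to a constant, $\beta_h$ is given by the same expression with $b_0\,\id_{M(h)}$ inserted.

The exponents $\ell h$ are nonnegative integers, and $\beta_0=0$ by (\ref{eq:kill}). So the form is holomorphic at $t=0$, and its pullback to $t=0$ is $\alpha_0=f(\Psi\otimes a\otimes\id_{P_M})$. By Hartogs' theorem, the form also extends over the curves with more than one node.

Finally, regard $f_a=f(\,\cdot\otimes a)$ as a holomorphic $p$-form with values in the unitary local system $E^*$. Let $\varpi$ be a K\"ahler form, and let $d=3g-3+n$. If $p\ge d$ there is nothing to prove. Otherwise Stokes' theorem gives
\[
\int_{\fm_{g,n}}\langle\nabla f_a,\nabla f_a\rangle\wedge\varpi^{d-p-1}=0 .
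\]
Since $\nabla f_a$ has type $(p+1,0)$, the integrand is a nonzero constant multiple of $|\nabla f_a|^2\varpi^d$. Hence $\nabla f_a=0$.
\end{proof}

\subsection{Verification of the axioms}\label{sec:verify}

For a Hermitian super vector space $X$ with a homogeneous orthonormal basis $\{\varphi\}$, put
\[
K_X=\sum_\varphi\epsilon_\varphi\,\varphi\otimes\overline\varphi\ \in X\otimes\overline X,
\]
where $\epsilon_\varphi=1$ for even $\varphi$ and $\epsilon_\varphi=\sqrt{-1}$ for odd $\varphi$. This tensor is even and independent of the basis. It is additive for orthogonal sums. The choice of $\epsilon$ ensures that $K_{X\otimes X'}=K_X\otimes K_{X'}$ under the Koszul rule.

The tensor $K_E$ is a parallel section of $E\otimes\overline E$ on $\fm_{g,n}$. Define
\begin{equation}\label{eq:Lambda}
\Lambda_{g,n}\Bigl(\bigotimes_ia_i\otimes\overline{a_i'}\Bigr)
=\Bigl[(f\wedge\overline f)\Bigl(K_E\otimes\bigotimes_ia_i\otimes\overline{a_i'}\Bigr)\Bigr].
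\end{equation}
Locally, the form in brackets is
\[
\sum_\varphi\pm\epsilon_\varphi\,f(\varphi\otimes a)\wedge\overline{f(\varphi\otimes a')},
\]
where $\varphi$ runs over a parallel orthonormal frame. By Proposition~\ref{pr:ext}, it is a smooth closed form of type $(p,p')$ on $\fm_{g,n}$. Thus (\ref{eq:Lambda}) defines a class in $H^{p,p'}(\M_{g,n})$. This gives part (1) of Theorem~\ref{th:main}.

Rescaling the norm of a module $M$, or reversing its parity, amounts to tensoring $M$ with a Hermitian super line. Since $K$ is multiplicative, this changes (\ref{eq:Lambda}) by the same nonzero constant for each occurrence of $M$. We use this constant to identify $P_{M^\vee}\otimes\overline{P_{M^\vee}}$ with the corresponding summand of $\ch$. Put
\[
\Delta=\sum_M\id_{P_M}\otimes\overline{\id_{P_M}}\ \in\ch\otimes\ch .
\]
This tensor is even and nondegenerate. Let $\eta$ be its inverse.

Axiom C1 holds because $E$, its Hermitian form and the map $f$ are equivariant.

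We prove C2 and C3 together. Near a general point of a boundary divisor, Propositions~\ref{pr:sew} and~\ref{pr:unit} give
\[
K_E=\sum_M(S\otimes\overline S)\,K_{E(\widetilde C;M_\bullet,M,M^\vee)} .
\]
By Proposition~\ref{pr:ext}, the pullback of the form (\ref{eq:Lambda}) to the divisor is then the form (\ref{eq:Lambda}) for $\widetilde C$, with $\Delta$ inserted at $x',x''$. If $\widetilde C$ is disconnected, the latter form is a product, because $K$ and $f$ are multiplicative.

To pass to cohomology, consider the normalization of the divisor in $\fm_{g,n}$, with the two branches of the node ordered. It is a smooth stack. It maps to $\fm_{g-1,n+2}$ or to $\fm_{g_1,n_1+1}\times\fm_{g_2,n_2+1}$, and this map is an isomorphism on coarse spaces. Our two smooth forms agree on a dense open subset of this stack, and so everywhere. This proves C2 and C3.

For C4, propagation identifies $E_{g,n+1}(M_\bullet,V)$ isometrically with $\pi^*E_{g,n}(M_\bullet)$. It preserves correlation functions, so $f(\varphi\otimes a\otimes\vac)=\pi^*f(\varphi\otimes a)$ on $\MM_{g,n+1}$. The map $\pi$ pulls smoothing parameters back to monomials in smoothing parameters, so it lifts to $\fm_{g,n+1}\to\fm_{g,n}$. The first equation of C4 follows by continuity. The space $E_{0,3}(M,M',V)$ is zero unless $M'\cong M^\vee$. For $M'=M^\vee$ it is spanned by the canonical pairing, which is even and has length one. Hence $\Lambda_{0,3}(\,\cdot\otimes\cdot\otimes e_0)=\eta$. By C1, this also shows that $\eta$ is supersymmetric.

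It remains to prove part (2). If $a=a'$, all the $\varphi$ which contribute to (\ref{eq:Lambda}) have the same parity. So the form is a fourth root of unity times
\[
w=(\sqrt{-1})^{p^2}\sum_\varphi f(\varphi\otimes a)\wedge\overline{f(\varphi\otimes a)} .
\]
The form $w$ is nonnegative on every $p$-dimensional complex subspace of a tangent space of $\fm_{g,n}$. It therefore has nonnegative integral over every $p$-dimensional subvariety. Moreover $\int w\wedge\varpi^{d-p}>0$ unless $f_a=0$. This completes the proof of Theorem~\ref{th:main}. \qed

\section{Minimal models and Gelfand-Dickey hierarchies}

\subsection{The $r$-spin theories}

Let $r\ge3$, and let $V$ be the simple $N=2$ algebra with $\chat=(r-2)/r$. We recall its representation theory from \cite{A,CLRW}. The simple modules are labeled by pairs $(l,m)$, with $0\le l\le r-2$, $m\in\nz/2r$ and $l+m$ even, subject to the identification
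\[
(l,m)\sim(r-2-l,\ m+r).
\]
In a fusion product the labels $m$ add, and the labels $l$ follow the fusion rules of $\mathfrak{sl}_2$ at level $r-2$. The modules which contain chiral primaries are $M_j=(j,j)$, for $0\le j\le r-2$. The space $P_{M_j}$ is spanned by one vector $a_j$, of charge $j/r$. In particular $V^\vee\cong M_{r-2}$. Thus $\ch$ is even, with basis $e_j=a_j\otimes\overline{a_j}$.

\begin{lm}\label{lm:nonzero}
If $M_{r-2}$ occurs in $M_{j_1}\boxtimes\dots\boxtimes M_{j_n}$, with $n\ge3$, then $\Lambda_{0,n}(e_{j_1}\otimes\dots\otimes e_{j_n})\ne0$.
\end{lm}

\begin{proof}
Three-point blocks are intertwining operators. So the hypothesis and Proposition~\ref{pr:sew} show that $E\ne0$. By part (2) of Theorem~\ref{th:main}, it suffices to show that a local parallel section $\varphi$ with $f(\varphi\otimes a)=0$ is zero.

We prove by induction on the total twisted weight that $\varphi$ vanishes on all vectors, for all curves and coordinates. By (\ref{eq:kill}), the module $M_j$ is spanned by monomials in $T_{-k},J_{-k},Q_{-k},b_{-k}$, with $k\ge1$, applied to $a_j$. We order them with the modes of $b$ on the right. On a tensor product of monomials in $b$ alone, $\varphi$ vanishes by assumption. Any other tensor product of monomials is obtained by applying $T_{-k}$, $J_{-k}$ or $Q_{-k}$, at some point $x_i$, to a vector $m$ of lower weight.

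For $T_{-k}$, the value of $\varphi$ is a derivative of $\varphi(m)$ along the moduli space, and so is zero. For $J_{-k}$ and $Q_{-k}$, place the points in $\nc$ and apply the residue theorem with the function $(z-x_i)^{-k}$. This expresses the value through nonnegative modes applied to $m$ at the other points, so it is again zero. A change of coordinates only adds terms of lower weight.
\end{proof}

\begin{thm}
After rescaling the basis, the metric and the cohomological degree, $\Lambda$ is the $r$-spin CohFT. In particular, its descendant potential is the potential of the $\KdV_r$ hierarchy.
\end{thm}

\begin{proof}
By Theorem~\ref{th:main}, the class $\Lambda_{g,n}(\bigotimes e_{j_i})$ has complex degree
\[
D=\frac1r\Bigl((r-2)(g-1)+\sum j_i\Bigr).
\]
By Lemma~\ref{lm:nonzero}, $\Lambda_{0,3}(e_i\otimes e_j\otimes e_k)\ne0$ exactly when $i+j+k=r-2$. The lemma also applies to the labels $(1,1,r-2,r-2)$, since their fusion product contains $(0,2r-2)\sim(r-2,r-2)$.

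Rescale the $e_j$ so that $e_j=e_1^j$ in the Frobenius algebra. Next, replace $\eta$ by $s^{-1}\eta$ and $\Lambda_{g,n}$ by $s^{g-1}\Lambda_{g,n}$, with $s$ chosen so that the nonzero three-point numbers are $1$. Finally, multiply the classes of degree $D$ by $t^D$, with $t$ chosen so that
\[
\int_{\M_{0,4}}\Lambda_{0,4}(e_1\otimes e_1\otimes e_{r-2}\otimes e_{r-2})=\frac1r .
\]
These operations preserve the axioms. The $r$-spin theory is the only CohFT with flat identity which has degree $D$ and these three- and four-point numbers. Indeed, the WDVV equations determine its genus-zero part \cite{W,PPZ2}, and Teleman's theorem determines the rest \cite{Te,PPZ}. The last statement is now the theorem of \cite{FSZ}.
\end{proof}

\subsection{A conjecture}

For every admissible $V$, part (1) of Theorem~\ref{th:main} provides a grading operator $\mu$ on $\ch$, with $\mu(a\otimes\overline{a'})=(q-\chat/2)\,a\otimes\overline{a'}$ for $a$ of charge $q$. It plays the role of the Hodge grading in the Virasoro conjecture for projective varieties \cite{EHX}, for which a proof has recently been proposed in \cite{LW}.

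\begin{conj}
The total descendant potential of $\Lambda$ is annihilated by the Virasoro operators of \cite{EHX}, formed with the grading $\mu$ and with the first Chern class replaced by zero.
\end{conj}

When $\Lambda$ is generically semisimple and $q=q'$ on $\ch$, this follows from \cite{Te}. We leave the general case open.

\end{document}
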